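\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ent}{ent}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title[Bochner--Riesz means for arbitrary convex domains]{Bochner--Riesz means associated to arbitrary convex domains in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Bochner--Riesz means of every positive order, associated to an arbitrary bounded convex domain in $\R^d$, are bounded on $L^p$ for $\frac{2d}{d+1}\le p\le\frac{2d}{d-1}$. No smoothness or curvature is assumed. This follows from a H\"ormander type theorem for functions of the Minkowski functional, which has the sharp order whenever $|\frac1p-\frac12|<\frac1d$. We also prove the reverse square function estimate for all convex domains up to the exponent $\frac{2d}{d-1}$. Both results come from a weighted $L^2$ inequality, for weights that satisfy an $A_1$ type condition on every line.
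\end{abstract}
\maketitle

\section{Introduction}

By a \emph{convex domain} we mean a bounded open convex set $\Omega\subset\R^d$. If $0\in\Omega$, its Minkowski functional is $\rho(\xi)=\inf\{t>0:\xi\in t\Omega\}$, and multipliers $m\circ\rho$ are called quasiradial. The basic examples are the Bochner--Riesz multipliers $(1-\rho)_+^\lambda$. Put
\[
\beta(p)=\Big|\frac1p-\frac12\Big|.
\]
For the ball, $(1-\rho)^\lambda_+$ can be an $L^p$ multiplier only if $\lambda>d\beta(p)-\frac12$ \cite{herz}. The Bochner--Riesz conjecture says that this condition is sufficient when $\lambda>0$. Its critical case is $p=\frac{2d}{d-1}$.

In the plane the conjecture is a theorem of Carleson and Sj\"olin \cite{cs}, and convexity is the only property of the disc that it needs. Seeger and Ziesler \cite{sz} proved it for every planar convex domain, with improvements for $p>4$ that depend on a dimension of the boundary. Cladek \cite{cl1} proved kernel estimates for the wave multipliers $e^{i\rho}$ of such domains, together with H\"ormander type theorems for $m\circ\rho$. Further planar results are in \cite{cl2,cl3,roy1,roy2}. At the critical exponent these arguments rely on $L^4$ orthogonality, which is special to the plane.

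For the ball in higher dimensions, the conjecture follows from the local smoothing theorem in a recent manuscript of OpenAI \cite{oai}; see the account of Wang \cite{wang}, and \cite{oai3} for $d=3$. Temur \cite{temur} deduced reverse square function estimates for the light cone and for elliptic quadrics. That method rests on an exact conservation law for Gaussian filters of a wave, and so on the fact that the surface is a quadric. For a general convex domain in dimension $d\ge3$, we know of no result in the literature that gives boundedness for all $\lambda>0$ at any $p\ne2$.

We prove this in the whole range suggested by the ball. Let $B$ be the closed unit ball. After a dilation we may assume that
\begin{equation}\label{norm}
B\subset\Omega\subset 2^MB .
\end{equation}
Fix a nonzero $\phi\in C_c^\infty(0,\infty)$, and let $L^2_\alpha$ be the Sobolev space on $\R$.

\begin{theorem}\label{mult}
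Let $d\ge2$ and let $\Omega$ be a convex domain satisfying \eqref{norm}. If $\beta(p)<\frac1d$ and $\alpha>\max\{\frac12,d\beta(p)\}$, then
\[
\|m\circ\rho\|_{M^p(\R^d)}\le C\sup_{t>0}\|\phi\, m(t\cdot)\|_{L^2_\alpha},
\]
where $C$ depends only on $d,p,\alpha,\phi$ and $M$.
\end{theorem}

For $d=2$ and $\frac43\le p\le4$ this is \cite[Corollary 6.2]{cl1}, which extends a theorem of Carbery, Gasper and Trebels \cite{cgt}. The function $(1-t)^\lambda_+$ satisfies the hypothesis when $\alpha<\lambda+\frac12$, so we obtain the following.

\begin{corollary}\label{br}
For every convex domain containing the origin, $(1-\rho)_+^\lambda\in M^p(\R^d)$ if $\beta(p)<\frac1d$ and $\lambda>\max\{0,d\beta(p)-\frac12\}$. In particular this holds for all $\lambda>0$ when $\frac{2d}{d+1}\le p\le\frac{2d}{d-1}$.
\end{corollary}

The ball shows that the lower bound on $\lambda$ is sharp. Some upper bound on $\beta(p)$ is also necessary. Take the cylinder $\rho(\xi)=\max\{|\xi'|,|\xi_d|\}$. By de Leeuw's theorem we may restrict $(1-\rho)_+^\lambda$ to $\xi_d=\frac12$. Near $|\xi'|=\frac12$ the restriction is a smooth function plus a smooth nonvanishing multiple of $(\frac14-|\xi'|^2)_+$. Hence no order $\lambda$ works if $\beta(p)\ge\frac3{2(d-1)}$. We do not decide the range $\frac1d\le\beta(p)<\frac{3}{2(d-1)}$, and we do not prove local smoothing for $e^{it\rho(D)}$.

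\subsection*{Square function estimates}
For $y\in\Omega$ let
\[
S(y)=S_\Omega(y)=\{u:\ y+u\in\overline\Omega,\ y-u\in\overline\Omega\},
\]
and let $\|\cdot\|_y$ be the norm with unit ball $S(y)$. The sets $y+S(y)$ are the Macbeath regions of $\Omega$ \cite{elr}. For the ball they are the usual caps of dimensions $\delta^{1/2}\times\dots\times\delta^{1/2}\times\delta$. A set $Y\subset\Omega$ is \emph{$s$-separated} if $\|z-y\|_y\ge s$ for all distinct $y,z\in Y$. Given $0<r<1$, $s>0$ and $R\ge2$, we consider the following situation.

\smallskip
\begin{enumerate}[($*$)]
\item $\Omega\subset2^MB$ is a convex domain and $Y\subset\Omega$ is finite and $s$-separated. For each $y\in Y$ we have $R^{-1}B\subset S(y)$, and $f_y\in L^2$ has Fourier support in $y+rS(y)$.
\end{enumerate}

\begin{theorem}\label{sq}
Assume $(*)$, with $d\ge2$. For $2\le p\le\frac{2d}{d-1}$ and $\eps>0$,
\[
\Big\|\sum_y f_y\Big\|_p\le CR^\eps\Big\|\Big(\sum_y|f_y|^2\Big)^{1/2}\Big\|_p,
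\]
where $C$ depends only on $d,p,\eps,r,s,M$.
\end{theorem}

\subsection*{Weighted estimates}
Let $H$ be a bounded, strictly positive function on the nonempty compact convex subsets of $\R^d$. We call $H$ \emph{admissible} if $x\mapsto H(x+E)$ is continuous for each $E$, if $H(F)\le H(E)$ whenever $E\subset F$, and if
\begin{equation}\label{adm}
\frac1b\sum_{k=0}^{b-1}H\big(E+[k,k+1]v\big)\le A\log b\cdot H\big(E+[0,b]v\big)
\end{equation}
for all $E$, all $v\in\R^d$ and all integers $b\ge2$. Here $A\ge2$ is an absolute constant, fixed in Lemma \ref{pot}. The \emph{weight} of $H$ is
\[
w(x)=H(x+B).
\]
One can think of $H(E)$ as the infimum of the weight over $E$. Then \eqref{adm} is an $A_1$ condition on every line, with a loss that depends only on the number of steps.

\begin{theorem}\label{weighted}
Assume $(*)$, with $d\ge1$, and let $H$ be admissible. For every $\eps>0$,
\[
\int\Big|\sum_y f_y\Big|^2w\le CR^\eps\sum_y\int|f_y|^2w,
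\]
where $C$ depends only on $d,\eps,r,s,M$.
\end{theorem}

No Lebesgue exponent appears here. The exponent $\frac{2d}{d-1}$ comes from the next statement.

\begin{proposition}\label{major}
Let $d\ge2$ and $R\ge2$, and let $g\ge0$ be supported in $RB$ with $\|g\|_d\le1$. There is an admissible $H$ such that
\[
\int_{x+B}g^d\le w(x)^d\quad\text{for all }x,\qquad
\int\frac{w(x)^d\,dx}{(1+|x|/R)^{d+1}}\le C_d(\log R)^d .
\]
\end{proposition}

Stein \cite{stein} proposed to control Bochner--Riesz operators in weighted $L^2$ by Kakeya type maximal functions. The strongest forms of that proposal are false \cite{cairo}. Theorem \ref{weighted} is a substitute that is still strong enough for the $L^p$ problem.

The proof of Proposition \ref{major} takes from \cite{oai,wang} the idea of solving a quaternionic Monge--Amp\`ere equation with three active real variables in each coordinate. We solve it once, in all variables, and apply an inequality of B\l ocki \cite{blocki}. We use no conservation law and no theorem of \cite{oai}.

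Theorem \ref{weighted} is proved by the broad--narrow method of Bourgain and Guth \cite{bg}, with an induction on dimension. The broad case there uses $d$ transversal directions. We use instead a tree of nested simplices of directions, and the main new step is a weighted inequality for such trees (Proposition \ref{key}). Its proof uses the entropy duality of \cite{cc} and entropy increments across scales as in \cite{hs}. The underlying principle is that a measure with large fibers in nearby directions must be uniform in the transverse variable. This principle is also behind \cite{hochman,orponen,wu}. We pass from the inequality for trees to waves by induction on scales, as in \cite{bct,guth}.

\subsection*{Notation}
The \emph{spectrum} of a function is its Fourier support. We write $n=d-1$, $\|f\|_w^2=\int|f|^2w$, and $\omega_\ell(x)=\ell^{-d}(1+|x|/\ell)^{-10d}$. The polar of a symmetric convex body $K$ is $K^\circ$, and $\|\cdot\|_K$ is its norm. Implicit constants never depend on $H$ or $R$, and they depend on $\Omega$ only through $M$.

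\section{Preliminaries on convex domains and weights}

\begin{lemma}\label{geom}
Let $\Omega$ be a convex domain and $y,z\in\Omega$.
\begin{enumerate}[\rm(i)]
\item If $t=\|z-y\|_y$, then $S(z)\subset(1+t)S(y)$. If $t<1$, then also $(1-t)S(y)\subset S(z)$.
\item If $\Lambda\ge0$ is concave on $\overline\Omega$, then $\Lambda\le2\Lambda(y)$ on $y+S(y)$.
\item If $Y$ is $s$-separated and $r<1$, the sets $y+rS(y)$, $y\in Y$, have overlap $O_{d,r,s}(1)$.
\item Let $0<\kappa\le\frac18$. Every relatively compact $Y\subset\Omega$ splits into finitely many groups. The groups have $\frac\kappa2$-separated centers $z\in Y$, and $\|y-z\|_z\le\kappa$ for $y$ in the group of $z$. For $y,y'$ in that group, $y+rS(y)\subset z+(r+2\kappa)S(z)$ when $r\le1$, and $\|y'-y\|_y\le\frac12$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t>0$ the point $z'=y-(z-y)/t$ lies in $\overline\Omega$, and $y=(z+tz')/(1+t)$. So $z\pm u\in\overline\Omega$ implies $y\pm u/(1+t)\in\overline\Omega$. The second inclusion in (i) is the triangle inequality. Part (ii) follows from $\Lambda(y+u)+\Lambda(y-u)\le2\Lambda(y)$.

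If $\xi\in y+rS(y)$, then $\|\cdot\|_\xi\approx\|\cdot\|_y$ by (i). Such points $y$ therefore form a separated subset of a bounded ball for $\|\cdot\|_\xi$, which gives (iii). For (iv), take a maximal $\frac\kappa2$-separated subset of $Y$ and use (i).
\end{proof}

If $H$ is admissible, so is $E\mapsto H(\Phi(E)+F)$, for any affine map $\Phi:\R^k\to\R^d$ and any compact convex $F$. By Jensen's inequality, so is $H^\gamma$ for $0<\gamma\le1$.

\begin{lemma}\label{wt}
Let $H$ be admissible, $K$ a symmetric convex body and $b\ge2$. The following hold with constants independent of $K$ and $b$.
\begin{enumerate}[\rm(i)]
\item $H(x'+K)\lesssim b(\log b)^{d+1}H(x+bK)$ for $x'\in x+bK$.
\item The mean of $H(x'+K)$ over $x'\in x+bK$ is $\lesssim(\log b)^dH(x+bK)$.
\item If $f$ has spectrum in a translate of $CK^\circ$ and $K'\supset b^{-1}K$, then
\[
\int|f(x)|^2H(x+K')\,dx\lesssim_C(\log b)^d\int|f(x)|^2H(x+K)\,dx .
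\]
\end{enumerate}
\end{lemma}

\begin{proof}
By affine invariance assume $B\subset K\subset\sqrt dB$. If a cube $Q$ is cut into $k^d$ equal cubes $Q'$, then \eqref{adm}, used once in each coordinate direction, gives
\begin{equation}\label{cubes}
\avg_{Q'}H(Q')\le(A\log k)^dH(Q).
\end{equation}
With $k$ bounded this yields a \emph{doubling property}: $H(E)\lesssim H(F)$ if $E$ contains a ball of radius $\approx1$ and $E\cup F$ has diameter $\lesssim1$.

Take $Q\supset x+bK$ of side $\approx b$, and cut it into cubes $Q'$ of diameter between $\frac12$ and $1$. If $x'\in Q'$, then $Q'\subset x'+K$, so \eqref{cubes} gives (ii). For (i), let $k=\lceil b\rceil$ and let $x'+kv$ be the center of some $Q'$. Then $|v|\lesssim1$, and doubling and \eqref{adm} give
\begin{align*}
H(x'+K)&\lesssim H(x'+K+[0,1]v)\\
&\lesssim b\log b\cdot H(x'+K+[0,k]v)\le b\log b\cdot H(Q').
\end{align*}
Now average over $Q'$. For (iii) use $|f|^2\lesssim|f|^2*\omega_1$. Parts (i) and (ii) show that $\omega_1*H(\cdot+K')\lesssim(\log b)^dH(\cdot+K)$.
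\end{proof}

In particular, for every $\eps>0$,
\begin{equation}\label{moderate}
H(x+K)\lesssim_\eps(1+\|x-x'\|_K)^{1+\eps}H(x'+K).
\end{equation}

We also need local orthogonality. If the $c/\ell$-neighborhoods of the spectra of the $f_i$ have bounded overlap, then
\begin{equation}\label{orth}
\Big|\sum_if_i\Big|^2*\omega_\ell\lesssim_c\sum_i|f_i|^2*\omega_\ell .
\end{equation}
To see this, multiply by a bump with spectrum in $(c/\ell)B$ and modulus at least one on a ball of radius $\ell$. Then apply Plancherel's theorem and average over the ball's center against $\omega_\ell$.

\section{Construction of weights}

In this section we prove Proposition \ref{major}. Call a function $\Psi$ on an open subset of $(\R^d)^3$ \emph{superharmonic on lines} if
\[
z\mapsto\Psi\big(p+(z_1v,z_2v,z_3v)\big),\qquad z\in\R^3,
\]
is superharmonic for every $p\in(\R^d)^3$ and $v\in\R^d$.

\begin{lemma}\label{pot}
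Let $\Psi>0$ be bounded, continuous and superharmonic on lines in $(\R^d)^3$. For compact convex $E$ put $\tilde E=E\times\frac12(E-E)\times\frac12(E-E)$. Then $H(E)=\min_{\tilde E}\Psi$ is admissible, with an absolute constant $A$.
\end{lemma}

\begin{proof}
Only \eqref{adm} needs proof. The map $E\mapsto\tilde E$ respects Minkowski sums. So the minimum that defines $H(E+[0,b]v)$ is attained at a point $p+(z_1^*v,z_2^*v,z_3^*v)$ with $p\in\tilde E$ and $|z^*|\le2b$. The function $u(z)=\Psi(p+(z_1v,z_2v,z_3v))$ is at least $H(E+[k,k+1]v)$ on $[k,k+1]\times[-\frac12,\frac12]^2$. It therefore suffices to show that
\[
\int_{[0,b]\times[-\frac12,\frac12]^2}u\lesssim b\log b\cdot u(z^*).
\]
By the Riesz representation, $u$ is a nonnegative constant plus a superposition of kernels $|z-\zeta|^{-1}$. For such a kernel the integral is $\lesssim\log b$ in all cases, and $\lesssim b/|\zeta|$ if $|\zeta|>4b$. The claim follows.
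\end{proof}

A smooth function $U$ on a domain in $\mathbb H^d$ is \emph{plurisubharmonic} if it is subharmonic on every right quaternionic line. Equivalently, its hyperhermitian Hessian $\Hess U=(\partial^2U/\partial\bar q_j\partial q_k)$ is nonnegative. The diagonal entries of $\Hess U$ are the Laplacians in the separate quaternionic variables. The Moore determinant $\det$ of a hyperhermitian matrix is the product of its eigenvalues, and it is a polynomial of degree $d$. Let $\mathsf D(U_1,\dots,U_d)$ be its polarization, evaluated at $\Hess U_1,\dots,\Hess U_d$.

\begin{quoted}[Alesker \cite{al1,al2}; see also Zhu \cite{zhu}]\label{alesker}\
\begin{enumerate}[\rm(i)]
\item The polarization of $\det$ is nonnegative on nonnegative matrices.
\item For smooth functions, one of which has compact support, the integral $\int U_0\,\mathsf D(U_1,\dots,U_d)$ is symmetric in $U_0,\dots,U_d$.
\item If $F$ is smooth and positive on a closed Euclidean ball in $\mathbb H^d$, there is a plurisubharmonic $U$, smooth on the closed ball and zero on its boundary, with $\det\Hess U=F$.
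\end{enumerate}
\end{quoted}

Let $U$ be as in (iii), so that $U\le0$. Let $V\le0$ be smooth and plurisubharmonic on the closed ball. Then B\l ocki's inequality holds:
\begin{equation}\label{blocki}
\int(-U)^d\det\Hess V\le d!\,\|V\|_\infty^d\int\det\Hess U .
\end{equation}
Here is his argument. Let $\Theta_0$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\delta]$ and to $1$ on $[2\delta,\infty)$. Let $\Theta_k(t)=\int_0^t\Theta_{k-1}$. Put $I_k=\int\Theta_k(-U)\,\mathsf D(V,\dots,V,U,\dots,U)$, with $k$ copies of $V$. For $k\ge1$ the function $\Theta_k(-U)$ has compact support, and $\Hess\Theta_k(-U)\ge-\Theta_{k-1}(-U)\Hess U$ because $\Theta_k$ is convex. Exchanging $\Theta_k(-U)$ with one copy of $V$ gives $I_k\le\|V\|_\infty I_{k-1}$. Now let $\delta\to0$.

\begin{proof}[Proof of Proposition \ref{major}]
We may assume that $R$ is large. Write points of $\mathbb H^d$ as $(x,y,y',u)\in(\R^d)^4$, and let $\Lambda=R^4$. Fix $\varphi\in C_c^\infty(\R^d)$ with $\varphi\ge0$ and $\varphi=1$ on $3B$. On the ball of radius $\Lambda$ solve
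\[
\det\Hess U=(g^d*\varphi)(x)\,\varphi(y)\varphi(y')+\Lambda^{-4d}
\]
with zero boundary values. The right side has integral $O(\Lambda^d)$. Put
\[
V=\sum_{j=1}^d\log(1+y_j^2+y_j'^2)-3d\log\Lambda .
\]
Then $V\le0$, and $\Hess V$ is diagonal with entries $4(1+y_j^2+y_j'^2)^{-2}$. For a large constant $C$ we have $\det\Hess(CV)>\det\Hess U$ everywhere. So $CV-U$ has no interior maximum. This and \eqref{blocki} give
\begin{equation}\label{Uup}
0\le-U\lesssim\log R,\qquad\int_{|y|,|y'|\le1}(-U)^d\lesssim\Lambda^d(\log R)^d .
\end{equation}

Let $a(x)=(\int_{x+B}g^d)^{1/d}$. It is at most $1$ and vanishes for $|x|>R+1$. Suppose $x_0\in x+B$, $|y_0|,|y_0'|\le1$ and $|u_0|\le\Lambda/4$, with $a(x)>0$. On the unit ball about $(x_0,y_0,y_0',u_0)$ we have $\det\Hess U\ge a(x)^d$, and so $\Delta U\ge a(x)$ by the arithmetic--geometric mean inequality. Since $U\le0$, the mean value inequality gives
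\begin{equation}\label{Ulow}
-U(x_0,y_0,y_0',u_0)\gtrsim a(x).
\end{equation}

We now remove the variable $u$. Fix $\zeta\in C_c^\infty(\frac14B)$ with $\zeta\ge0$ and $\int\zeta=1$. For $p=(x,y,y')$ with $|p|\le R^3$ put
\[
\Psi_0(p)=-\int U(p,\Lambda u)\zeta(u)\,du .
\]
For $v\in\R^d$ let $L_v=(v\cdot\partial_x)^2+(v\cdot\partial_y)^2+(v\cdot\partial_{y'})^2$. Plurisubharmonicity gives $L_vU+(v\cdot\partial_u)^2U\ge0$. Integrating by parts in $u$, we find $L_v\Psi_0\le C_1\Lambda^{-2}(\log R)|v|^2$. Hence
\[
\Psi_1=\Psi_0+R^{-1}+C_1\Lambda^{-2}(\log R)(R^6-|p|^2)
\]
is superharmonic on lines, and $R^{-1}\le\Psi_1-\Psi_0\lesssim R^{-1}$.

The function $\Psi_2(p)=R^2/(2|p|)$ is also superharmonic on lines, and $\Psi_2\le\Psi_1$ for $R^3/2\le|p|\le R^3$. Let $\Psi=\min(\Psi_1,\Psi_2)$ for $|p|\le R^3$, and $\Psi=\Psi_2$ elsewhere. Lemma \ref{pot} gives an admissible $H$. By \eqref{Ulow}, and because $\Psi_2\ge1$ for $|p|\le2R$, we have $w\gtrsim a$. On the other hand,
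\[
w(x)\le\min_{|y|,|y'|\le1}\Psi_0(x,y,y')+CR^{-1}\quad\text{for }|x|\le R^3/2,
\]
and $w(x)\le R^{-1}$ for all other $x$. The required upper bound now follows from \eqref{Uup}. Finally, multiply $H$ by a constant.
\end{proof}

\section{A weighted inequality for trees of directions}

Let $d\ge2$, and write points of $\R^d$ as $(t,x)\in\R\times\R^n$. Let $J\ge1$, $\eta>0$ and $h_0>\dots>h_J>0$. A \emph{tree} with these parameters is a family of points $v_\alpha\in[-1,1]^n$, indexed by $\alpha\in\{0,\dots,n\}^J$, with the following property. Suppose that $0\le i<J$, and that $\alpha^0,\dots,\alpha^n$ have the same first $i$ entries and pairwise distinct $(i+1)$-st entries. Then the matrix with columns $v_{\alpha^j}-v_{\alpha^0}$, $1\le j\le n$, has all its singular values in $[h_{i+1},\eta h_i]$. Put $\theta=d^{-J}$.

\begin{proposition}\label{key}
For every $\eps>0$ there are integers $b,J$ and a number $\eta\in(0,1)$ with the following property. For every tree with parameters $J,\eta,(h_i)$, every admissible $H$, every power $L$ of $b$, and all $\varrho_\alpha\ge0$,
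\[
\int_{[0,L]^d}w(t,x)\prod_\alpha\varrho_\alpha(x-tv_\alpha)^\theta\,dt\,dx\le CL^{1+\eps}H([0,L]^d)\prod_\alpha\Big(\int_{\R^n}\varrho_\alpha\Big)^\theta .
\]
The constant $C$ depends only on $d,\eps$ and $h_J$.
\end{proposition}

We reduce this to a statement about one simplex. We write $\Ent$ for Shannon entropy and $\ent$ for differential entropy. Let $b$ be a large integer, $\eta=b^{-4}$ and $L=b^N$. Let $P=(T,X)$ be a random point of $[0,L)^d$, and put
\[
Y_v=X-Tv,\qquad T_k=\lfloor T/b^k\rfloor\quad(k\in\mathbb Z).
\]
With $Z$ an independent standard Gaussian vector in $\R^n$, define
\[
F_k(v,h)=\Ent\big(T_{k-4}\mid T_k,\ Y_v+b^khZ\big),\qquad F(v,h)=\frac1N\sum_{k=1}^NF_k(v,h).
\]
These quantities lie in $[0,4\log b]$, and they are nondecreasing in $h$.

\begin{lemma}\label{simplex}
Let $v_0,\dots,v_n\in[-1,1]^n$, and suppose that the matrix $\Gamma$ with columns $v_j-v_0$ has its singular values in $[h',\eta h]$. Then
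\begin{multline*}
\E\log\frac{w(P)}{H([0,L]^d)}+\Ent(T_0\mid Y_{v_0})\\
\le N\Big(\log b+C\log\log b+Cb^4\sum_{j=0}^n\big(F(v_j,h)-F(v_j,h')\big)^{1/2}\Big)+C',
\end{multline*}
where $C$ depends only on $d$, and $C'$ only on $d$, $b$ and a lower bound for $h'$.
\end{lemma}

\begin{proof}[Proof that Lemma \ref{simplex} implies Proposition \ref{key}]
We may assume that the $\varrho_\alpha$ are bounded and that the integral $I$ on the left is positive. Let the density of $P$ be the integrand divided by $I$. For each $\alpha$,
\[
\ent(P)=\ent(Y_{v_\alpha})+\ent(T\mid Y_{v_\alpha})\le\ent(Y_{v_\alpha})+\Ent(T_0\mid Y_{v_\alpha}).
\]
Jensen's inequality gives $\E\log\varrho_\alpha(Y_{v_\alpha})+\ent(Y_{v_\alpha})\le\log\int\varrho_\alpha$. Hence
\begin{align*}
\log I&=\E\log w(P)+\theta\sum_\alpha\E\log\varrho_\alpha(Y_{v_\alpha})+\ent(P)\\
&\le\E\log w(P)+\avg_\alpha\Ent(T_0\mid Y_{v_\alpha})+\theta\sum_\alpha\log\int\varrho_\alpha .
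\end{align*}

Take $J\ge4b^8\log b$. By telescoping there is $i<J$ such that
\[
\avg_\alpha\big(F(v_\alpha,h_i)-F(v_\alpha,h_{i+1})\big)\le b^{-8}.
\]
Choose uniformly at random a tuple $(\alpha^0,\dots,\alpha^n)$ as in the definition of a tree, for this $i$. Each $\alpha^j$ is then uniformly distributed. Averaging Lemma \ref{simplex} over the tuple gives
\[
\E\log\frac{w(P)}{H([0,L]^d)}+\avg_\alpha\Ent(T_0\mid Y_{v_\alpha})\le N(\log b+C\log\log b)+C'.
\]
It remains to choose $b$ so large that $C\log\log b\le\eps\log b$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{simplex}]
Let
\[
Q_k=\big\{(t,x):|t|\le b^k,\ \Gamma^{-1}(x-tv_0)\in[-b^{k+1},b^{k+1}]^n\big\},
\]
and put $u_k=\log H(P+Q_{k-1})-\log H(P+Q_k)$. By Lemma \ref{wt}, the sum $\sum_{k=1}^Nu_k$ differs from $\log(w(P)/H([0,L]^d))$ by at most $C'$. Also $\Ent(T_0\mid Y_{v_0})=\sum_{k=1}^N\Ent(T_{k-1}\mid T_k,Y_{v_0})$, because $T_N=0$. By concavity of the square root, it suffices to prove for each $k$ that
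\begin{equation}\label{step}
\E u_k+\Ent(T_{k-1}\mid T_k,Y_{v_0})\le\log b+C\log\log b+Cb^4\sum_{j=0}^n\delta_j^{1/2},
\end{equation}
where $\delta_j=F_k(v_j,h)-F_k(v_j,h')$.

Fix $k$ and use the coordinates $(b^{-k}t,\ b^{-k}\Gamma^{-1}(x-tv_0))$. The velocities become $e_0=0,e_1,\dots,e_n$, and
\[
Q_{k-1}=[-b^{-1},b^{-1}]\times[-1,1]^n,\qquad Q_k=[-1,1]\times[-b,b]^n .
\]
Write $P=(T_k+\tilde T,\tilde X)$ with $\tilde T\in[0,1)$. Let $\tau=b^{-4}\lfloor b^4\tilde T\rfloor$, and let $\iota=\lfloor b\tau\rfloor$ be the first digit of $\tau$.

\subsubsection*{Approximate independence}
In these coordinates the noise $b^khZ$ has covariance $\Sigma\ge\eta^{-2}I$, and the noise $b^kh'Z$ has covariance at most $I$. Let $G,G'$ be centered Gaussians with covariances $I$ and $\Sigma-I$, independent of each other and of $P$. Put
\[
W_j=\tilde X-\tilde Te_j+G,\quad O_j=(T_k,W_j+G'),\quad W=W_0,\quad O=O_0 .
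\]
Then $\Ent(\tau\mid O_j)=F_k(v_j,h)$, while
\[
\Ent(\tau\mid O_j,W_j)=\Ent(\tau\mid T_k,W_j)\ge F_k(v_j,h').
\]
By Pinsker's inequality, the law of $(\tau,W_j,O_j)$ is within $O(\delta_j^{1/2})$ in total variation of a law under which the first two entries are independent given the third.

The laws of $(\tau,W_j,O_j)$ and $(\tau,W-\tau e_j,O)$ differ by $O(b^{-4})$. Indeed, given $P$, one passes from the first to the second by translating $G$ by $(\tilde T-\tau)e_j$ and $G'$ by $\tau e_j$. The first translation has size at most $b^{-4}$. The second has size at most $1$, while $G'$ has covariance $\gtrsim b^8I$.

Now condition on $O=o$. Let $a$ be the law of $\tau$, and let $\mu_t$ be the law of $W$ given also that $\tau=t$. Write $\mathcal T_z$ for translation of measures by $z$, and $\|\cdot\|$ for the total variation norm. We have shown that there are probability measures $\nu_0,\dots,\nu_n$, depending on $o$, such that
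\[
\mathcal E(o):=\sum_{j=0}^n\sum_ta(t)\,\|\mathcal T_{-te_j}\mu_t-\nu_j\|
\]
satisfies
\begin{equation}\label{err}
\E\,\mathcal E(O)\lesssim b^{-4}+\sum_j\delta_j^{1/2}.
\end{equation}
By the triangle inequality,
\begin{equation}\label{invar}
\sum_{t,t'}a(t)a(t')\sum_{j=1}^n\|\mathcal T_{(t-t')e_j}\nu_0-\nu_0\|\lesssim\mathcal E(o).
\end{equation}

\subsubsection*{Growth of the weight}
For $0\le i<b$ and $y\in\R^n$ put
\[
u(i,y)=\log H\big((T_k+i/b,y)+Q_{k-1}\big)-\log H\big((T_k,y)+Q_k\big).
\]
Monotonicity of $H$ and Lemma \ref{wt}(i) give
\begin{equation}\label{ubound}
0\le u\le\log b+C\log\log b,\qquad|u_k-u(\iota,W)|\lesssim\log(2+|G|).
\end{equation}
We claim that
\begin{equation}\label{claim}
\E[u(\iota,W)\mid O=o]+\Ent(\iota\mid O=o)\le\log b+C\log\log b+Cb^3(\log b)\,\mathcal E(o).
\end{equation}
Since $\Ent(\iota\mid O)\ge\Ent(T_{k-1}\mid T_k,Y_{v_0})$, the estimates \eqref{err}, \eqref{ubound} and \eqref{claim} together imply \eqref{step}.

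Suppose first that the set $\{|t-t'|\ge1/b\}$ has $a\otimes a$-measure less than $1/b$. Then some three values of $\iota$ have total probability at least $1-1/b$. So $\Ent(\iota\mid O=o)\lesssim1$, and \eqref{claim} follows from \eqref{ubound}.

Otherwise \eqref{invar} provides $\Delta\in[1/b,1)$ with $\|\mathcal T_{\Delta e_j}\nu_0-\nu_0\|\lesssim b\,\mathcal E(o)$ for all $j$. Let $l$ run over $\{0,\dots,\lceil b/\Delta\rceil-1\}^n$. Then $\|\mathcal T_{\Delta l}\nu_0-\nu_0\|\lesssim b^3\mathcal E(o)$. As $0\le u\lesssim\log b$, we obtain
\[
\E[u(\iota,W)\mid O=o]\le\int\sum_ta(t)\avg_lu(\lfloor bt\rfloor,y+\Delta l)\,d\nu_0(y)+Cb^3(\log b)\,\mathcal E(o).
\]
For each $y$, Jensen's inequality bounds the integrand by
\[
\log b-\Ent(\iota\mid O=o)+\log\avg_{i,l}e^{u(i,y+\Delta l)} .
\]
The last average is $\lesssim(\log b)^d$. To see this, note that $H((T_k,y+\Delta l)+Q_k)\approx H((T_k,y)+Q_k)$ by doubling. The points $(T_k+i/b,y+\Delta l)$ form a grid of mesh $b^{-1}\times\Delta\times\dots\times\Delta$ in a box comparable to $(T_k,y)+Q_k$. By doubling again, the average of $H(\cdot+Q_{k-1})$ over this grid is comparable to its mean over the box, and Lemma \ref{wt}(ii) applies. This proves \eqref{claim}.
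\end{proof}

\section{The weighted square function estimate}

We prove Theorem \ref{weighted} by induction on $d$. Since $w$ is bounded and $r<1$ is arbitrary, we may assume that the $f_y$ are Schwartz functions. If $d=1$, then $\#Y\lesssim\log R$ and the Cauchy--Schwarz inequality suffices. So let $d\ge2$, and assume the theorem in dimension $d-1$ for all values of $r,s,M$.

\subsection*{The broad estimate}
Let $(\tau,\xi)$ be the variables dual to $(t,x)$.

\begin{lemma}\label{broad}
Let $\eps>0$ and let $(v_\alpha)$ be a tree as in Proposition \ref{key}. There is $L=L(d,\eps,h_J)$ with the following property. Let $R\ge1$, and let $f_\alpha$ have spectrum in
\[
\{|\tau+v_\alpha\cdot\xi-\varphi_\alpha(\xi)|\le1/R\},
\]
where $\varphi_\alpha$ has Lipschitz constant at most $1/L$. Put
\[
I(\ell)=\int H(p+\ell B)\prod_\alpha\big(|f_\alpha|^2*\omega_\ell(p)\big)^\theta\,dp .
\]
Then $I(1)\lesssim_LR^{2\eps}I(R)$.
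\end{lemma}

\begin{proof}
Let $L$ be a power of $b$. We show that $I(\ell)\le CL^\eps I(L\ell)$ when $L\ell\le R$, with $C=C(d,\eps,h_J)$. The lemma then follows by iteration, once $L^\eps\ge C$. After rescaling we may take $\ell=1$ and $R=L$.

Let $\square=a+[0,L]^d$, and define
\[
\varrho_\alpha(y)=\sup\big\{|f_\alpha|^2*\omega_1(t,y+tv_\alpha):\ (t,y+tv_\alpha)\in\square\big\},
\]
with $\sup\emptyset=0$. We claim that
\begin{equation}\label{flux}
\int\varrho_\alpha\lesssim L^n\,|f_\alpha|^2*\omega_L(a).
\end{equation}
Since $\omega_1\lesssim\omega_1*1_B$ and $\omega_1*\omega_L\lesssim\omega_L$, it is enough to prove this with $1_B$ in place of $\omega_1$ in the definition of $\varrho_\alpha$.

Let $F=f_\alpha\,\chi((\cdot-a)/L)$, where $\chi$ is a Schwartz function with spectrum in $B$ and $|\chi|\ge1$ on $2dB$. Let $\widehat{F_j}$ be the restriction of $\widehat F$ to $\xi\in j+[0,1)^n$, for $j\in\mathbb Z^n$. By \eqref{orth}, $|f_\alpha|^2*1_B\lesssim\sum_j|F_j|^2*\omega_1$ on $\square$. On the spectrum of $F_j$, the function $\tau+v_\alpha\cdot\xi$ varies by $O(1/L)$. So Bernstein's inequality gives
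\[
\sup_t|F_j(t,y+tv_\alpha)|^2\lesssim L^{-1}\int|F_j(t,y+tv_\alpha)|^2\,dt .
\]
Convolve with $\omega_1$, sum in $j$ and integrate in $y$. This bounds the left side of \eqref{flux} by $CL^{-1}\|F\|_2^2$, which proves the claim.

By Proposition \ref{key} and \eqref{flux}, the part of $I(1)$ over $\square$ is at most
\[
CL^{d+\eps}H(a+LB)\prod_\alpha\big(|f_\alpha|^2*\omega_L(a)\big)^\theta .
\]
Now integrate in $a$.
\end{proof}

\subsection*{The narrow estimate}
This is where the induction hypothesis enters.

\begin{lemma}\label{narrow}
Let $(f_z)_{z\in Z}$ be Schwartz functions satisfying $(*)$ with $R=1/h$, and let $e$ be a unit vector. Suppose that for each $z$ there is a unit vector $\nu_z\perp e$ with $\sup_{\xi\in\Omega}\nu_z\cdot(\xi-z)\le C_0h$. Then for every $\eps>0$,
\[
\Big\|\sum_zf_z\Big\|_w^2\lesssim_{\eps,C_0}h^{-\eps}\sum_z\|f_z\|_w^2 .
\]
\end{lemma}

\begin{proof}
Let $\pi$ be the orthogonal projection onto $e^\perp$. Then $\pi S_\Omega(z)\subset S_{\pi\Omega}(\pi z)$. So the restriction of $f_z$ to any translate $x_0+e^\perp$ has spectrum in $\pi z+rS_{\pi\Omega}(\pi z)$. By doubling, the restriction of $w$ is comparable to the weight of the admissible function $E\mapsto H(x_0+E+B)$.

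Group the points $\pi z$ in $\pi\Omega$ by Lemma \ref{geom}(iv), with $\kappa=(1-r)/8$. Apply Theorem \ref{weighted} in dimension $d-1$ to the sums over the groups, and integrate in $x_0$. At the cost of a factor $Ch^{-\eps/2}$, we may therefore assume that $Z$ is a single group.

Fix $z_0\in Z$. Let $\nu=\nu_{z_0}$ and $\Lambda(\xi)=\sup_{\xi'\in\Omega}\nu\cdot(\xi'-\xi)$. This function depends only on $\pi\xi$. Lemma \ref{geom}(ii), applied in $\pi\Omega$, gives $\Lambda(z)\le2C_0h$ for $z\in Z$. Hence the cap $\Omega'=\Omega\cap\{\Lambda<5C_0h\}$ satisfies $S_{\Omega'}(z)=S_\Omega(z)$ for $z\in Z$.

Repeat the argument of the first two paragraphs with $\Omega'$ and the projection $\pi'$ onto $\nu^\perp$. It remains to show that each new group has $O(1)$ elements. Let $z,z'$ be in one such group, and put $u=\pi'(z'-z)$. Then $u\in S_{\pi'\Omega'}(\pi'z)$, so $z\pm u+a_\pm\nu\in\overline\Omega$ for some $|a_\pm|\le5C_0h$. Since also $z+hB\subset\overline\Omega$, convexity gives $z\pm cu\in\overline\Omega$ with $c=c(C_0)>0$. As $z'-z=u+O(h)\nu$, it follows that $\|z'-z\|_z\lesssim1$. The same holds with $z$ and $z'$ exchanged. By Lemma \ref{geom}(i), all the norms $\|\cdot\|_z$ in the group are comparable. Separation then bounds the size of the group.
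\end{proof}

\subsection*{Reduction to a single depth}
Fix $r$ and $s$, and let $\kappa=(1-r)/8$. Let $D(R)$ be the least constant in the inequality
\begin{equation}\label{Ddef}
\int\Big|\sum_yf_y\Big|^2H(x+S(o)^\circ)\,dx\le D(R)\sum_y\int|f_y|^2H(x+S(o)^\circ)\,dx .
\end{equation}
Here $\Omega$ is any convex domain, $o\in\Omega$, $H$ is admissible, $Y\subset\Omega$ is $s$-separated, and $f_y$ has spectrum in $y+rS(y)$. We require that, for some $R'\le R$ and all $y\in Y$,
\[
\|y-o\|_o\le d,\qquad R'\le\max\{1,\|y-o\|_y\}\le2R' .
\]
This definition is affinely invariant. By Lemma \ref{geom}(i), $\#Y\lesssim R^d$, so $D(R)<\infty$.

\begin{proposition}\label{Dprop}
$D(R)\lesssim_\eps R^{3\eps}$ for every $\eps>0$.
\end{proposition}

\begin{proof}[Proof that Proposition \ref{Dprop} implies Theorem \ref{weighted}]
Let $o$ be the center of the John ellipsoid of $\Omega$, so that $\Omega\subset o+dS(o)$. Then $cR^{-1}B\subset S(o)\subset CB$, and $\|y-o\|_y\lesssim R$ for $y\in Y$. By Lemma \ref{wt}(iii), we may replace $w$ on the left side by $H(\cdot+S(o)^\circ)$, at the cost of a factor $C(\log R)^d$. Split $Y$ into $O(\log R)$ classes according to the size of $\|y-o\|_y$, and apply \eqref{Ddef}. Finally use $H(\cdot+S(o)^\circ)\lesssim w$.
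\end{proof}

The rest of this section proves Proposition \ref{Dprop}. Consider a configuration as in \eqref{Ddef} with $R'=R$ large. We may assume that $o=0$ and $B\subset S(0)\subset\sqrt dB$. The weight in \eqref{Ddef} is then comparable to $w$. Also $|y|\lesssim1$ and $cR^{-1}B\subset S(y)\subset CB$ for $y\in Y$. For $\sigma\subset Y$ write $f_\sigma=\sum_{y\in\sigma}f_y$.

Let $\ell_y=\|y\|_y\in[R,2R]$. The point $y^*=(1+1/\ell_y)y$ lies on $\partial\Omega$. Choose a normal $\nu_y$ with $\nu_y\cdot y^*=1$ and $\nu_y\cdot\xi\le1$ for $\xi\in\Omega$. Then $|\nu_y|\approx1$, and by Lemma \ref{geom}(ii),
\begin{equation}\label{slab}
1-2/R\le\nu_y\cdot\xi\le1\qquad\text{for }\xi\in y+S(y).
\end{equation}
After splitting $Y$ into $2d$ classes, and permuting and reflecting coordinates, we may assume that $\nu_y$ is a positive multiple of $(1,v_y)$ with $v_y\in[-1,1]^n$. We call $v_y$ the \emph{velocity} of $y$.

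\subsection*{Rescaling}
For $1/R\le h\le\frac12$ let $\Omega_h$ be the intersection of $(1-h)^{-1}\Omega$ with a large fixed open ball. Denote its Macbeath sets by $S_h$. If the ball is large enough, then for $y\in Y$,
\begin{equation}\label{Sh}
S_h(y)=(1-h)^{-1}S((1-h)y)\supset S(y)+hB .
\end{equation}
The inclusion holds because $(1-h)^{-1}\Omega\supset\Omega+hB$. Applied in $\Omega_h$, Lemma \ref{geom}(iv) splits any subset of $Y$ into $O(h^{-d})$ groups, which we call \emph{$h$-groups}. We claim that if $\sigma$ is contained in an $h$-group, then
\begin{equation}\label{rescale}
\|f_\sigma\|_w^2\lesssim(\log1/h)^d\,D(3hR)\sum_{y\in\sigma}\|f_y\|_w^2 .
\end{equation}

Let $z$ be the center of the group, and put $o'=(1-h)z$. For $y\in\sigma$ put $y'=(1-h)y$. Then $\|y'-o'\|_{o'}\le\kappa$. Also $\|y-y'\|_{y'}\le1$, since $y$ and $(1-2h)y$ lie in $\Omega$. By Lemma \ref{geom}(i), $\|y-o'\|_{o'}\le2$. Moreover $\|y-y'\|_y=h\ell_y\ge1$, and
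\[
\|y'-o'\|_y\le(1+h\ell_y)\|y'-o'\|_{y'}\le h\ell_y/2 .
\]
Thus $hR/2\le\|y-o'\|_y\le3hR$. After splitting $\sigma$ into three classes, we may apply \eqref{Ddef} with the point $o'$. The spectrum of $f_\sigma$ lies in $o'+5S(o')$, and $hB\subset S(o')\subset CB$. So Lemma \ref{wt} lets us pass from $w$ to $H(\cdot+S(o')^\circ)$ and back, with a loss of $C(\log1/h)^d$. This proves \eqref{rescale}.

\subsection*{The decomposition}
Take $J$ and $\eta$ from Proposition \ref{key}, and put $h_0=2n/\eta$. Small constants $h_1>\dots>h_J$ will be chosen below, in this order and independently of $R$. Let $L$ be as in Lemma \ref{broad}. Put $\delta_i=\eta h_i/(2d)$ for $1\le i<J$, and $\delta_J=\min\{\eta h_J/(2d),1/L\}$.

We define nested partitions of $Y$, starting from $\mathcal V_0=\{Y\}$. To obtain $\mathcal G_i$, split each member of $\mathcal V_{i-1}$ into $h_i$-groups. To obtain $\mathcal V_i$, split each member of $\mathcal G_i$ into sets whose velocities have diameter at most $\delta_i$, using a grid. Then $\#\mathcal V_i\le N_i$, where $N_i$ depends only on $h_1,\dots,h_i$ and the fixed parameters. The members of $\mathcal V_i$ contained in $P\in\mathcal V_{i-1}$ are the \emph{children} of $P$. The members of $\mathcal V_J$ are the \emph{leaves}. In each $P\in\mathcal V_i$ mark one point, and call its velocity $v_P$.

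Let $\chi$ be a Schwartz function with $\|\chi\|_2=1$ and spectrum in $rh_JB$. For $a\in\R^d$ put $\|f\|_{(a)}=\|\chi(\cdot-a)f\|_w$, so that
\[
\int\|f\|_{(a)}^2\,da=\|f\|_w^2 .
\]
Fix $a$, and let $\mathfrak m(a)$ be the maximum of $\|f_P\|_{(a)}$ over the leaves. Call a leaf $P$ \emph{rich} if $\|f_P\|_{(a)}\ge\mathfrak m(a)/N_J$. Recursively, call $P\in\mathcal V_{i-1}$ \emph{rich} if the marked velocities of its rich children do not all lie within $C_1h_i$ of a single hyperplane in $\R^n$.

We choose $C_1=C_1(d)$ so that a rich $P$ has $n+1$ rich children whose marked velocities span a simplex containing a ball of radius $2h_i$. This is possible: the convex hull of the marked velocities has width at least $2C_1h_i$, and it lies in a bounded dilate of a simplex of maximal volume. From any vertex, the edge matrix of this simplex has singular values at least $2h_i$. Replacing the marked velocities by other velocities from the same children changes that matrix by at most $h_i$ in norm.

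\subsubsection*{The case that $Y$ is rich}
Choose such children recursively. We obtain rich leaves $P_\alpha$ whose marked velocities form a tree. Therefore
\begin{equation}\label{richcase}
\|f_Y\|_{(a)}^2\le N_J^4\prod_\alpha\|f_{P_\alpha}\|_{(a)}^{2\theta}.
\end{equation}
The number of possible families $(P_\alpha)$ is bounded independently of $R$. Fix one, and let $P=P_\alpha$. Write the half-space $\{\nu_y\cdot(\tau,\xi)\le1\}$ as $\{\tau+v_y\cdot\xi\le c_y\}$. By \eqref{slab}, on the spectrum of $f_P$ we have
\[
|\tau+v_P\cdot\xi-\varphi(\xi)|\lesssim1/R,\qquad\varphi(\xi)=\min_{y\in P}\big(c_y-(v_y-v_P)\cdot\xi\big).
\]
The function $\varphi$ has Lipschitz constant at most $\delta_J\le1/L$. By \eqref{moderate}, $\|f\|_{(a)}^2\lesssim w(a)\,|f|^2*\omega_1(a)$. So Lemma \ref{broad} bounds the integral in $a$ of the right side of \eqref{richcase} by
\[
CR^{2\eps}\sum_\alpha\int H(a+RB)\,|f_{P_\alpha}|^2*\omega_R(a)\,da .
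\]
The $c/R$-neighborhoods of the spectra of the $f_y$ have bounded overlap, by Lemma \ref{geom}(iii). Also $\omega_R*H(\cdot+RB)\lesssim H(\cdot+RB)\le w$. Hence \eqref{orth} shows that the points $a$ for which $Y$ is rich contribute at most
\begin{equation}\label{broadtotal}
C_*R^{2\eps}\sum_y\|f_y\|_w^2
\end{equation}
to $\|f_Y\|_w^2$. Here $C_*$ depends on the $h_i$ but not on $R$.

\subsubsection*{The case that $Y$ is not rich}
Suppose that $P\in\mathcal V_{i-1}$ is not rich, and write $h=h_i$. There is a unit vector $e$ such that $|\nu_y\cdot e|\lesssim h$ for the marked point $y$ of every rich child of $P$.

Consider the groups $\sigma\in\mathcal G_i$ in $P$ that contain a rich child. Let $z$ be the center of such a group, and let $y\in\sigma$ be the marked point of a rich child. By \eqref{Sh}, the function $\chi(\cdot-a)f_\sigma$ has spectrum in $z+(r+2\kappa)S_h(z)$. Let $\nu$ be the normalized projection of $\nu_y$ onto $e^\perp$. By \eqref{slab}, $\sup_{\xi\in\Omega_h}\nu\cdot(\xi-y)\lesssim h$. By Lemma \ref{geom}(ii), the same holds with $z$ in place of $y$. So Lemma \ref{narrow} applies to these groups, in the domain $\Omega_h$.

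The rest of $P$ is a union of children that are not rich. Hence
\[
\|f_P\|_{(a)}\le Ch_i^{-\eps/2}\Big(\sum_{\sigma\in\mathcal G_i}\|f_\sigma\|_{(a)}^2\Big)^{1/2}+\sum_{P'}\|f_{P'}\|_{(a)},
\]
where $P'$ runs over some of the children of $P$ that are not rich. Iterate this inequality, starting from $Y$. The leaves that are not rich contribute at most $\mathfrak m(a)$ in total. Thus
\begin{equation}\label{poorcase}
\|f_Y\|_{(a)}^2\le C\sum_{i=1}^JN_{i-1}^2h_i^{-\eps}\sum_{\sigma\in\mathcal G_i}\|f_\sigma\|_{(a)}^2+C\sum_{P\in\mathcal V_J}\|f_P\|_{(a)}^2,
\end{equation}
where $C$ does not depend on the $h_i$.

\subsection*{Conclusion of the proof}
The partitions $\mathcal G_i$ and $\mathcal V_J$ do not depend on $a$, and each leaf lies in an $h_J$-group. Integrate \eqref{poorcase} in $a$, apply \eqref{rescale}, and add \eqref{broadtotal}. Since $D$ is nondecreasing, we obtain, after enlarging $C_*$ to account for bounded values of $R'$,
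\[
D(R)\le C\sum_{i=1}^JN_{i-1}^2h_i^{-2\eps}D(3h_iR)+C_*R^{2\eps}
\]
for all large $R$. Choose $h_1,\dots,h_J$ successively so small that the preceding arguments apply and that
\[
3h_i\le\tfrac12,\qquad CN_{i-1}^2h_i^{-2\eps}(3h_i)^{3\eps}\le\frac1{2J}.
\]
Induction on dyadic ranges of $R$ then gives $D(R)\lesssim R^{3\eps}$. This proves Proposition \ref{Dprop}, and hence Theorem \ref{weighted}. \qed

\section{$L^p$ estimates}

Let $2<p<\infty$, $q=(p/2)'$ and $\gamma=d/q=2d\beta(p)$, and assume $\gamma<2$. Let $G\ge0$ be supported in $a+RB$, with $\|G\|_q\le1$. Apply a translate of Proposition \ref{major} to $G^{q/d}$. The resulting weight satisfies $G*1_B\lesssim w^\gamma$ by H\"older's inequality, and so $G*\omega_1\lesssim w^\gamma$ by \eqref{moderate}. Therefore
\begin{equation}\label{dual1}
\int|F|^2G\lesssim\int|F|^2w^\gamma
\end{equation}
whenever the spectrum of $F$ has diameter $\lesssim1$. H\"older's inequality also gives, for every $f$,
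\begin{equation}\label{dual2}
\int|f|^2w^\gamma\lesssim(\log R)^\gamma\,\big\|(1+|\cdot-a|/R)^df\big\|_p^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{sq}]
The case $p=2$ follows from Lemma \ref{geom}(iii). Otherwise $0<\gamma\le1$, so $H^\gamma$ is admissible. Let $\chi_a=\chi((\cdot-a)/R)$, where $\chi$ is a Schwartz function with spectrum in $\frac{1-r}2B$ and $|\chi|\ge1$ on $B$. The functions $\chi_af_y$ satisfy $(*)$ with $\frac{1+r}2$ in place of $r$. By duality, \eqref{dual1}, Theorem \ref{weighted} and \eqref{dual2},
\[
\int_{a+RB}\Big|\sum_yf_y\Big|^p\lesssim R^\eps\int\Big(\sum_y|f_y(x)|^2\Big)^{p/2}(1+|x-a|/R)^{-d-1}\,dx .
\]
Now integrate in $a$.
\end{proof}

\subsection*{Quasiradial multipliers}
Assume \eqref{norm}. For $R\ge8$ and $m\in C^1$ supported in $[\frac14,4]$, put
\[
a_j=\sup_{|Rt-j|\le1}\big(|m(t)|+R^{-1}|m'(t)|\big),\qquad\|m\|_{R}=\Big(\sum_{j\in\mathbb Z}a_j^2\Big)^{1/2}.
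\]

\begin{proposition}\label{wmult}
Let $H$ be admissible and $1\le\gamma<2$. For every $\eps>0$,
\[
\|m(\rho(D))f\|_{w^\gamma}\lesssim R^{\frac{\gamma-1}2+\eps}\,\|m\|_R\,\|f\|_{w^\gamma}.
\]
\end{proposition}

\begin{proof}
We may assume that $f\in L^2$. Write $m=\sum_jm_j$, using a smooth partition of unity, with $m_j$ supported where $|Rt-j|\le1$. In the domain $\Omega_j=\{R\rho<j+2\}$, apply Lemma \ref{geom}(iv) with $\kappa=\frac18$ to the shell $\{|R\rho-j|\le1\}$. Let $Y_j$ be the set of centers. For $y\in Y_j$, the set $S(y)$ refers to $\Omega_j$, and it contains $R^{-1}B$.

The concave function $j+2-R\rho$ takes a value in $[1,3]$ at $y$. On $y+\frac12S(y)$ it therefore lies in $[\frac12,6]$, and it is $O(1)$-Lipschitz for $\|\cdot\|_y$. In particular the sets $y+\frac12S(y)$ have bounded overlap as both $j$ and $y$ vary. There are $R^{O(1)}$ of them.

Put $\varphi_y(\xi)=(2-8\|\xi-y\|_y)_+$ and
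\[
\mu_y=(m_j\circ\rho)\,\varphi_y\Big/\max\Big\{1,\sum_{y'\in Y_j}\varphi_{y'}\Big\}.
\]
Then $m_j\circ\rho=\sum_{y\in Y_j}\mu_y$. Each $\mu_y$ is supported in $y+\frac14S(y)$ and is $O(a_j)$-Lipschitz for $\|\cdot\|_y$. Let $P_y$ be a smooth multiplier operator adapted to $y+\frac12S(y)$, with symbol equal to $1$ on $y+\frac14S(y)$. Let $w_y=H(\cdot+S(y)^\circ)$. The proposition follows from the next three estimates, by the triangle and Cauchy--Schwarz inequalities in $j$:
\begin{align}
\|m_j(\rho(D))f\|_{w^\gamma}^2&\lesssim R^{\gamma-1+\eps}\sum_{y\in Y_j}\|\mu_y(D)f\|_{w_y^\gamma}^2,\label{e1}\\
\|\mu_y(D)f\|_{w_y^\gamma}&\lesssim a_j\|P_yf\|_{w_y^\gamma},\label{e2}\\
\sum_j\sum_{y\in Y_j}\|P_yf\|_{w_y^\gamma}^2&\lesssim R^\eps\|f\|_{w^\gamma}^2.\label{e3}
\end{align}

For \eqref{e1}, let $F_y=\mu_y(D)f$ and $W=H(\cdot+RB)$. Let $\chi_a$ be as in the preceding proof, but with $\chi$ having spectrum in $\frac14B$. On $a+RB$ we have $w\lesssim R(\log R)^{d+1}W(a)$, by Lemma \ref{wt}(i). Theorem \ref{weighted} and Lemma \ref{wt}(iii) then give
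\[
\int_{a+RB}\Big|\sum_yF_y\Big|^2w^\gamma\lesssim R^{\gamma-1+\eps}W(a)^{\gamma-1}\sum_y\int|\chi_aF_y|^2w_y .
\]
Integrate in $a$, and use \eqref{moderate} for $W$ and the inequality $W\le w_y$.

For \eqref{e2}, change coordinates so that $S(y)$ is comparable to $B$. Split the kernel of $\mu_y$ smoothly into dyadic pieces supported in $2^kB$, $k\ge0$. Since $\mu_y$ is Lipschitz, the $k$-th piece has norm $O(a_j2^{-k})$ on $L^2$. Fix $\gamma'\in(\gamma,2)$. By \eqref{moderate}, $w_y^\gamma$ varies by a factor $O(2^{k\gamma'})$ on balls of radius $C2^k$. So the $k$-th piece has norm $O(a_j2^{-k+k\gamma'/2})$ on $L^2(w_y^\gamma)$, and this is summable. Now use $\mu_y(D)=\mu_y(D)P_y$.

For \eqref{e3}, write the left side as
\[
\int_0^\infty\sum_y\int_{\{w_y^\gamma>\sigma\}}|P_yf|^2\,dx\,d\sigma,
\]
and let $f_\sigma=f1_{\{w^\gamma>R^{-\eps}\sigma\}}$. By Plancherel's theorem and bounded overlap, $f_\sigma$ contributes $\lesssim\int_0^\infty\|f_\sigma\|_2^2\,d\sigma=R^\eps\|f\|^2_{w^\gamma}$.

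For $f-f_\sigma$, let $k_y$ be the kernel of $P_y$, and write $\langle x\rangle_y=1+\|x\|_{S(y)^\circ}$. By \eqref{moderate}, $w_y(x)\lesssim\langle x-x'\rangle_y^2\,w(x')$. So if $w_y(x)^\gamma>\sigma\ge R^\eps w(x')^\gamma$, then $\langle x-x'\rangle_y\gtrsim R^{\eps/4}$. By the Cauchy--Schwarz inequality, each $y$ contributes at most
\[
C\iint_{\langle x-x'\rangle_y\gtrsim R^{\eps/4}}|k_y(x-x')|\,\langle x-x'\rangle_y^4\,|f(x')|^2w(x')^\gamma\,dx\,dx' .
\]
This is $\lesssim_NR^{-N}\|f\|_{w^\gamma}^2$ for every $N$, and \eqref{e3} follows.
\end{proof}

As in \cite{cl1}, we combine different dyadic scales by the following result. In it $\Phi$ is a nonzero smooth radial function with compact support away from the origin, and $\Lambda_\eps$ is the H\"older space.

\begin{quoted}[Seeger \cite{seeger}]\label{seeger}
Let $1<p_0<\infty$ and $\eps>0$. If the functions $\Phi\,\mu(t\cdot)$, $t>0$, have norm at most one in $M^{p_0}$ and in $\Lambda_\eps$, then $\|\mu\|_{M^p}\lesssim1$ whenever $\beta(p)<\beta(p_0)$.
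\end{quoted}

\begin{proof}[Proof of Theorem \ref{mult}]
The conditions on $p$ are open, and $m\circ\rho$ is locally H\"older continuous away from the origin because $\alpha>\frac12$. By Theorem \ref{seeger} and a partition of unity, it suffices to prove that $\|m\circ\rho\|_{M^p}\lesssim\|m\|_{L^2_\alpha}$ for $m$ supported in $[\frac12,2]$. By duality we may assume $p\ge2$. Choose $p_1>p$ so that $\gamma=2d\beta(p_1)$ satisfies $1\le\gamma<\min\{2,2\alpha\}$.

We first show that, for $m$ as in Proposition \ref{wmult},
\begin{equation}\label{local}
\|m\circ\rho\|_{M^p}\lesssim R^{\frac{\gamma-1}2+\eps}\|m\|_R .
\end{equation}
Let $\varphi\in C_c^\infty(B)$ equal $1$ near the origin. For $k\ge0$, let $T_k$ be the operator obtained by multiplying the kernel of $m\circ\rho$ by $\varphi(x/(2^kR))$. Its symbol is an average of translates of $m\circ\rho$. Each translate has the same norm on $L^2(w^\gamma)$, and has support of bounded diameter.

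Let $f$ be supported in a cube of side $2^kR$, so that $T_kf$ is supported in a ball of radius $C2^kR$. Apply \eqref{dual1} to each translate, with this radius and the exponent $p_1$. Then apply Proposition \ref{wmult} and \eqref{dual2}. Summing over a tiling by such cubes, we find
\[
\|T_k\|_{L^{p_1}\to L^{p_1}}\lesssim(1+k)R^{\frac{\gamma-1}2+\eps}\|m\|_R .
\]
The function $m\circ\rho$ is bounded by $\|m\|_R$ and has Lipschitz constant at most $R\|m\|_R$. So on $L^2$ we have $\|T_0\|\lesssim\|m\|_R$ and $\|T_{k+1}-T_k\|\lesssim2^{-k}\|m\|_R$. Since $2\le p<p_1$, interpolation and summation in $k$ give \eqref{local}.

Finally, let $m\in L^2_\alpha$ be supported in $[\frac12,2]$. Decompose $m$ into Littlewood--Paley pieces, and multiply each by a cutoff that is supported in $[\frac14,4]$ and equals $1$ on $[\frac12,2]$. This gives $m=\sum_{l\ge3}m^l$, with
\[
\|\partial^im^l\|_2\lesssim2^{l(i-\alpha)}\|m\|_{L^2_\alpha},\qquad i=0,1,2 .
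\]
The Sobolev inequality on intervals of length $2^{-l}$ gives $\|m^l\|_{2^l}\lesssim2^{l(1/2-\alpha)}\|m\|_{L^2_\alpha}$. By \eqref{local},
\[
\|m^l\circ\rho\|_{M^p}\lesssim2^{l(\gamma/2-\alpha+\eps)}\|m\|_{L^2_\alpha},
\]
which is summable when $\eps$ is small.
\end{proof}

\begin{thebibliography}{99}
\bibitem{al1} S. Alesker, \emph{Non-commutative linear algebra and plurisubharmonic functions of quaternionic variables}, Bull. Sci. Math. 127 (2003), 1--35.
\bibitem{al2} S. Alesker, \emph{Quaternionic Monge--Amp\`ere equations}, J. Geom. Anal. 13 (2003), 205--238.
\bibitem{bct} J. Bennett, A. Carbery and T. Tao, \emph{On the multilinear restriction and Kakeya conjectures}, Acta Math. 196 (2006), 261--302.
\bibitem{blocki} Z. B\l ocki, \emph{Estimates for the complex Monge--Amp\`ere operator}, Bull. Polish Acad. Sci. Math. 41 (1993), 151--157.
\bibitem{bg} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.
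\bibitem{cairo} H. Cairo, \emph{A counterexample to the Mizohata--Takeuchi conjecture}, arXiv:2502.06137.
\bibitem{cgt} A. Carbery, G. Gasper and W. Trebels, \emph{Radial Fourier multipliers of $L^p(\R^2)$}, Proc. Nat. Acad. Sci. U.S.A. 81 (1984), 3254--3255.
\bibitem{cc} E. Carlen and D. Cordero-Erausquin, \emph{Subadditivity of the entropy and its relation to Brascamp--Lieb type inequalities}, Geom. Funct. Anal. 19 (2009), 373--405.
\bibitem{cs} L. Carleson and P. Sj\"olin, \emph{Oscillatory integrals and a multiplier problem for the disc}, Studia Math. 44 (1972), 287--299.
\bibitem{cl1} L. Cladek, \emph{Multiplier transformations associated to convex domains in $\R^2$}, arXiv:1508.04280.
\bibitem{cl2} L. Cladek, \emph{New $L^p$ bounds for Bochner--Riesz multipliers associated with convex planar domains with rough boundary}, arXiv:1509.05106.
\bibitem{cl3} L. Cladek, \emph{On the square function associated with generalized Bochner--Riesz means}, arXiv:1510.05199.
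\bibitem{elr} G. Ewald, D. G. Larman and C. A. Rogers, \emph{The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space}, Mathematika 17 (1970), 1--20.
\bibitem{guth} L. Guth, \emph{A short proof of the multilinear Kakeya inequality}, Math. Proc. Cambridge Philos. Soc. 158 (2015), 147--153.
\bibitem{herz} C. S. Herz, \emph{On the mean inversion of Fourier and Hankel transforms}, Proc. Nat. Acad. Sci. U.S.A. 40 (1954), 996--999.
\bibitem{hochman} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014), 773--822.
\bibitem{hs} M. Hochman and P. Shmerkin, \emph{Local entropy averages and projections of fractal measures}, Ann. of Math. 175 (2012), 1001--1059.
\bibitem{oai3} OpenAI, \emph{Bochner--Riesz multipliers in three dimensions}, preprint, September 2026.
\bibitem{oai} OpenAI, \emph{Local smoothing for the Euclidean wave equation}, manuscript, October 2026.
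\bibitem{orponen} T. Orponen, \emph{On the projections of Ahlfors regular sets in the plane}, preprint, 2024.
\bibitem{roy1} H. Roy, \emph{Improved $L^p$ bounds for Bochner--Riesz operators associated with rough convex domains in the plane}, arXiv:2401.13353.
\bibitem{roy2} H. Roy, \emph{Uniform decoupling for convex curves}, arXiv:2505.02981.
\bibitem{seeger} A. Seeger, \emph{Some inequalities for singular convolution operators in $L^p$-spaces}, Trans. Amer. Math. Soc. 308 (1988), 259--272.
\bibitem{sz} A. Seeger and S. Ziesler, \emph{Riesz means associated with convex domains in the plane}, Math. Z. 236 (2001), 643--676.
\bibitem{stein} E. M. Stein, \emph{Some problems in harmonic analysis}, Proc. Sympos. Pure Math. 35, Part 1 (1979), 3--20.
\bibitem{temur} F. Temur, \emph{The square function estimates for cones in arbitrary dimensions and elliptic quadrics}, arXiv:2611.07085.
\bibitem{wang} X. Wang, \emph{OpenAI's proof of the local smoothing conjecture: A harmonic analytic perspective}, arXiv:2611.30274.
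\bibitem{wu} M. Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, preprint, 2025.
\bibitem{zhu} J. Zhu, \emph{Dirichlet problem of quaternionic Monge--Amp\`ere equations}, J. Differential Equations 262 (2017), 171--199.
\end{thebibliography}

\end{document}
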